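\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem*{Rems}{Remarks}

\def\IR{\mathbb R}
\def\IZ{\mathbb Z}
\def\IC{\mathbb C}
\def\CC{\mathcal C}
\def\CM{\mathcal M}
\def\S{\Sigma}
\def\bdy{\partial}
\def\eps{\varepsilon}

\begin{document}
\title{Signatures of Stein Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(Y,\xi)$ be a closed contact $3$-manifold. We show that the signatures of its Stein fillings need not be bounded above. In fact there are links of surface singularities, among them Brieskorn homology spheres, for which every integer is the signature of a simply connected Stein filling. More precisely, for each $\eps>0$ we find a contact $3$-manifold whose simply connected Stein fillings realize all pairs $(e,\sigma)$ with $e$ large and
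$$-\Big(\frac35-\eps\Big)e\leq\sigma\leq\Big(\frac13-\eps\Big)e,$$
subject to the one necessary congruence modulo $4$. The constant $\frac13$ cannot be raised unless the symplectic Bogomolov--Miyaoka--Yau inequality is false.
\end{abstract}

\maketitle
\setcounter{section}{-1}
\section{Introduction}

Stipsicz \cite{s} proved that $2e+3\sigma$ is bounded below on the Stein fillings of a closed contact $3$-manifold, where $e$ is the Euler characteristic and $\sigma$ is the signature. He conjectured, as did Ozbagci and Stipsicz in \cite{os}, that $e$ and $\sigma$ each take only finitely many values. The lower bound on $e$ is elementary. Baykur and Van Horn-Morris \cite{bv1} showed that the upper bound on $e$ and the lower bound on $\sigma$ can both fail. Their examples, and the later ones in \cite{bv2}, \cite{dkp} and \cite{bmv}, grow by repeated use of a chain relation, which drives the signature to $-\infty$.

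This leaves one of the four bounds: {\em is the signature of the Stein fillings of a fixed contact $3$-manifold bounded above?} It is for planar contact structures, whose fillings are negative definite \cite{et}. To our knowledge the general case has remained open.

In this paper we show that the answer is no. Take any open book with connected binding, positive monodromy and sufficiently large genus, and add one full twist along the boundary. The resulting contact manifold has simply connected Stein fillings of {\em every} signature (Corollary~\ref{every}). Its fillings realize all admissible pairs $(e,\sigma)$ far out in a sector, and as the genus grows this sector tends to the whole region between the Noether line $\sigma=-\frac35e$ and the Bogomolov--Miyaoka--Yau (BMY) line $\sigma=\frac13e$ (Corollary~\ref{main}).

We control signatures by the method of Ozbagci \cite{oz}. He applied {\em Wall's nonadditivity formula} \cite{w} to the handles of a Lefschetz fibration over $D^2$ and obtained the signature as a sum of {\em relative signatures}, which are bounded and depend only on homological data. Applied to whole blocks of handles, this lets us take the vanishing cycles of a complex surface, move them to a larger fiber, and splice them into another fibration, at a bounded cost in signature however long the block is.

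Closed Lefschetz fibrations over $S^2$ with arbitrary signature were constructed by Baykur and Hamada (\cite{bh1}, \cite{bh2}). They do not by themselves answer our question. The complement of a fiber and a section has a boundary which depends on the self-intersection of the section, and this adds up under fiber sums. Our main point is that the self-intersection of a pair of sections can be traded for extra vanishing cycles, at a price which {\em does not depend on the genus} (Theorem~\ref{transfer}). We apply this to covers of the coverings' base for a variant of Hirzebruch's surfaces \cite{h}, in which the price is negligible.

Two further ingredients come from earlier work. One is a commutator relation of Baykur, Korkmaz and Monden \cite{bkm}. The other is the observation of Dalyan, Korkmaz and Pamuk \cite{dkp} that commutators with one fixed entry give long factorizations of a fixed mapping class. The use of base change to multiply Chern numbers goes back at least to Sommese \cite{so}.

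\section{Preliminaries}

\subsection{Mapping Class Groups}

Let $\S=\S_g^1$ be the compact oriented surface of genus $g\geq3$ with one boundary component, and let $\CM$ be its mapping class group. We write $t_c$ for the right-handed Dehn twist about $c$ and $\delta$ for a curve parallel to $\bdy\S$, and we put $[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}$. The twist $t_\delta$ is central in $\CM$ and acts trivially on homology.

\begin{Def}
A {\em positive word} is a formal product $w=t_{x_1}\cdots t_{x_\ell}$, possibly empty, in which every curve $x_i$ is nonseparating. Its length is $\ell(w)=\ell$. If the product equals $\phi\in\CM$, we call $w$ a {\em positive factorization} of $\phi$. For $\alpha\in\CM$, the word $\alpha w\alpha^{-1}$ is obtained by replacing each $x_i$ by $\alpha(x_i)$.
\end{Def}

Let $c_1,\dots,c_{2g}$ be a chain of curves onto which $\S$ retracts, and put $t_i=t_{c_i}$. Let $d_1,d_2$ be the boundary curves of a neighborhood of $c_1\cup c_2\cup c_3$. They are nonseparating and homologous. We need the following standard relations \cite{fm}:
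\begin{align}
t_\delta&=(t_1\cdots t_{2g})^{4g+2},\label{long}\\
t_{d_1}t_{d_2}&=(t_1t_2t_3)^4=(t_2t_1t_3t_2)^2\,t_1^2t_3^2,\label{short}\\
t_{a_1}t_{a_2}t_{a_3}t_{a_4}&=t_{b_1}t_{b_2}t_{b_3}.\label{lantern}
\end{align}
The second equality in (\ref{short}) holds in the braid group on four strands. We take the lantern relation (\ref{lantern}) in a four-holed sphere with connected complement, so that all seven curves are nonseparating. Define positive words
$$V=t_3\,(t_2t_1t_3t_2)^2,\qquad U=V\,t_1^2t_3,$$
of lengths $9$ and $12$. By (\ref{short}), $U$ is a positive factorization of $t_{d_1}t_{d_2}$, and $V$ is one of $t_{d_1}t_{d_2}t_1^{-2}t_3^{-1}$. In particular $V$ commutes in $\CM$ with $t_1$ and $t_3$.

\begin{Lem}\label{dominate}
\begin{itemize}
\item[(1)] For every $\phi\in\CM$ there are $k\geq0$ and a positive word $B$ with $\phi B=t_\delta^k$.
\item[(2)] {\rm(cf.\ \cite{dkp})} For every $\beta\in\CM$ there are $k,L\geq0$ with the following property. For every $\alpha\in\CM$ there is a positive word $B$ of length $L$ with $[\alpha,\beta]B=t_\delta^k$.
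\end{itemize}
\end{Lem}

\begin{proof}
Since $t_\delta$ is central, the set of $\phi$ satisfying (1) is closed under products and conjugation. It contains $t_1^{-1}$ trivially and $t_1$ by (\ref{long}). The conjugates of $t_1$ generate $\CM$, so (1) follows.

For (2), choose positive factorizations $B_1$ of $\beta t_\delta^{k_1}$ and $B_2$ of $\beta^{-1}t_\delta^{k_2}$. Then $B=B_1\cdot\alpha B_2\alpha^{-1}$ is a positive factorization of $[\alpha,\beta]^{-1}t_\delta^{k_1+k_2}$.
\end{proof}

\subsection{Lefschetz Fibrations and Stein Fillings}

A positive word $w$ on a compact surface $S$ determines a Lefschetz fibration $Z_S(w)\to D^2$ with fiber $S$. Its total space is $S\times D^2$ with one $2$-handle attached for each letter. It is unchanged by conjugating $w$ and by Hurwitz moves \cite{gs}. We abbreviate $Z_\S(w)$ to $Z(w)$. Then $e(Z(w))=1-2g+\ell(w)$, and $\pi_1(Z(w))$ is the quotient of $\pi_1(\S)$ by the curves of $w$.

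\begin{Thm}[\cite{lp}, \cite{ao}, \cite{p}]\label{stein}
If $w$ is a positive factorization of $\phi\in\CM$, then $Z(w)$ is a Stein filling of the contact $3$-manifold supported by the open book $(\S,\phi)$.
\end{Thm}

\begin{Def}
Put $\sigma(w)=\sigma(Z(w))$ and $\gamma(w)=(\ell(w),\sigma(w))\in\IZ^2$. The {\em geography} of $\phi\in\CM$ is
$$G(\phi)=\{\gamma(w)\ :\ w\text{ is a positive factorization of }\phi\}.$$
We also put $\Lambda=\{(x,y)\in\IZ^2: x+y\equiv0 \pmod 4\}$.
\end{Def}

Suppose that $w$ is a positive factorization of $t_\delta^k$. Then $Z(w)$ is the complement of a neighborhood of a fiber and a section of square $-k$ in a Lefschetz fibration $\bar Z(w)\to S^2$. This neighborhood has signature zero, so
\begin{equation}\label{closed}
\sigma(\bar Z(w))=\sigma(w),\qquad e(\bar Z(w))=\ell(w)-4(g-1).
\end{equation}
The sum $e+\sigma$ is divisible by $4$ for a closed almost complex $4$-manifold. Hence
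\begin{equation}\label{lattice}
G(t_\delta^k)\subset\Lambda .
\end{equation}

\subsection{Relative Signatures}

Let an oriented $4$-manifold $M=M_-\cup M_+$ be cut along a $3$-manifold $N_0$. Write $\bdy M_\pm=N_0\cup N_\pm$, where $N_-,N_0,N_+$ have a common boundary surface $F$. Let $A_-,A_0,A_+\subset H_1(F;\IR)$ be the kernels of the three maps induced by inclusion.

\begin{Thm}[\cite{w}]\label{wall}
The difference $\sigma(M)-\sigma(M_-)-\sigma(M_+)$ is the signature of a symmetric form on
$$\frac{A_+\cap(A_-+A_0)}{(A_+\cap A_-)+(A_+\cap A_0)},$$
and this form is determined by the three subspaces and the intersection pairing of $F$.
\end{Thm}

Ozbagci \cite{oz} takes one of the two pieces to be a single Lefschetz handle. The resulting relative signature of the handle is $-1$, $0$ or $1$. We use the same argument with an arbitrary block of handles. The function $\mu$ below is, up to conventions, Meyer's cocycle \cite{me}.

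\begin{Prop}\label{blocks}
Let $w_1,w_2$ be positive words on $\S$, with products $\phi_1,\phi_2$. Then
$$\sigma(w_1w_2)=\sigma(w_1)+\sigma(w_2)+\mu(\phi_1,\phi_2),$$
where $\mu$ depends only on the actions of $\phi_1$ and $\phi_2$ on $H_1(\S;\IR)$. Moreover $|\mu|\leq2g$, and $\mu=0$ if one of these actions is trivial.
\end{Prop}

\begin{proof}
Cut the base disk along an arc which separates the critical values of $w_1$ from those of $w_2$. This splits $Z(w_1w_2)$ into $Z(w_1)$ and $Z(w_2)$. Each of $N_-,N_0,N_+$ is a copy of $\S\times I$. The surface $F$ is the double of $\S$, so $H_1(F;\IR)=H_1(\S;\IR)\oplus H_1(\S;\IR)$. The three kernels are the graphs of $-1$, $-\phi_{1*}^{\pm1}$ and $-\phi_{2*}^{\pm1}$, with exponents fixed by the orientations.

The space in Theorem~\ref{wall} has dimension at most $\dim A_+=2g$, and it vanishes if two of the kernels coincide.
\end{proof}

We record three consequences.
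\begin{itemize}
\item[(a)] If a subword $w$ is replaced by a positive word $w'$ with the same product, then $\gamma$ changes by $\gamma(w')-\gamma(w)$, whatever the rest of the word is.
\item[(b)] For every $\phi$ and $k$ we have $G(t_\delta^k)+G(\phi)\subset G(t_\delta^k\phi)$.
\item[(c)] The signature $\sigma(w)$ depends only on the homology classes of the curves of $w$.
\end{itemize}
Note also that $|\sigma(w)|\leq b_2(Z(w))\leq\ell(w)$.

The values in the next lemma are known (see \cite{en}). We include the short computation.

\begin{Lem}\label{values}
\begin{itemize}
\item[(1)] For $m\geq1$ and $c$ nonseparating, $\sigma(t_c^m)=1-m$ and $\sigma((t_{d_1}t_{d_2})^m)=1-2m$.
\item[(2)] Replacing $t_{a_1}t_{a_2}t_{a_3}t_{a_4}$ by $t_{b_1}t_{b_2}t_{b_3}$ changes $\gamma$ by $(-1,1)$.
\item[(3)] Replacing $t_{d_1}t_{d_2}$ by $U$ changes $\gamma$ by $(10,-6)$.
\end{itemize}
The vectors $(-1,1)$ and $(10,-6)$ form a basis of $\Lambda$.
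\end{Lem}

\begin{proof}
(1) The group $H_2(Z(t_c^m))$ is generated by a chain of $m-1$ spheres of square $-2$. The second formula follows from (c).

(2) The classes of the $a_i$ satisfy exactly one relation, and it gives a sphere of square $-4$. So the first word has signature $-1$. The classes of the $b_i$ are independent, so the second word has signature $0$.

(3) Regard $U$ as a word on a two-holed torus. It describes the complement of a fiber and two disjoint $(-1)$-sections in an elliptic Lefschetz fibration with $12$ singular fibers. The closed manifold is $E(1)$, of signature $-8$. The neighborhood removed has form $\langle2\rangle\oplus2\langle-1\rangle$ over $\IR$. So the complement has signature $-7$. Enlarging the fiber to $\S$ only adds $1$-handles, hence $\sigma(U)=-7$. By (1), $\sigma(t_{d_1}t_{d_2})=-1$.

Finally, both vectors lie in $\Lambda$, and their determinant is $-4$.
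\end{proof}

\section{Main Theorems}

In this section $O(1)$ denotes a number or a vector which is bounded independently of the integer $m$.

We first show that a fixed power of $t_\delta$ has factorizations containing any power of a nonseparating twist, and we compute what this costs. The relation (\ref{commutators}) in the proof is a form of the one in \cite{bkm}.

\begin{Thm}\label{supply}
There is an integer $k_0$ with the following property. For every nonseparating curve $c\subset\S$ and every $m\geq0$ there is a positive word $P(c,m)$ such that
$$t_c^m\,P(c,m)=t_\delta^{k_0}\qquad\text{and}\qquad\gamma(P(c,m))=m\,(9,-5)+O(1).$$
\end{Thm}

\begin{proof}
After conjugation we may assume that $c=c_1$. Choose $\psi_1,\psi_2\in\CM$ with $\psi_1(d_1)=c_1$ and $\psi_2(d_2)=c_3$. The curves $d_1,d_2,c_1,c_3$ are disjoint, so in $\CM$ we have
\begin{equation}\label{commutators}
t_1^mV^m=(t_{d_1}^mt_1^{-m})(t_{d_2}^mt_3^{-m})=[t_{d_1}^m,\psi_1]\,[t_{d_2}^m,\psi_2].
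\end{equation}
By Lemma~\ref{dominate}(2) there are positive words $B_i$ with $[t_{d_i}^m,\psi_i]B_i=t_\delta^{k_i}$ for $i=1,2$, where $k_i$ and $\ell(B_i)$ do not depend on $m$. Put
$$P(c_1,m)=V^mB_2B_1,\qquad k_0=k_1+k_2.$$
Since $t_\delta$ is central, $t_1^mP(c_1,m)=t_\delta^{k_0}$. The length of $P(c_1,m)$ is $9m+O(1)$.

It remains to compute $\sigma(V^m)$. By Lemma~\ref{values}, for $m\geq1$,
$$\sigma(U^m)=\sigma((t_{d_1}t_{d_2})^m)-6m=1-8m.$$
The block $V$ commutes with $t_1$ and $t_3$, so these letters can be moved past it by Hurwitz moves which leave the block and the letter unchanged. Thus $U^m$ is Hurwitz equivalent to $V^mt_1^{2m}t_3^m$. Proposition~\ref{blocks} now gives
$$\sigma(V^m)=\sigma(U^m)-\sigma(t_1^{2m})-\sigma(t_3^m)+O(1)=-5m+O(1).$$
Appending $B_2B_1$ changes the signature by a bounded amount, again by Proposition~\ref{blocks}.
\end{proof}

The next theorem turns one closed Lefschetz fibration over the torus into a sector of Stein fillings of one contact manifold.

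\begin{Thm}\label{transfer}
Let $X\to T^2$ be a Lefschetz fibration of genus $h\geq2$ with only nonseparating vanishing cycles. Assume that it has two disjoint sections, of squares $-p_1\leq0$ and $-p_2\leq0$, and put $p=p_1+p_2$. Let $\CC\subset\IR^2$ be the cone of nonnegative combinations of
$$u=(10,-6)\qquad\text{and}\qquad u_X=\big(e(X)+9p,\ \sigma(X)-5p\big).$$
Then for each $g>h$ there are $k\geq1$ and $z\in\Lambda$ such that, on $\S_g^1$,
$$z+(\Lambda\cap\CC)\subset G(t_\delta^k).$$
\end{Thm}

\begin{proof}
{\em Step 1: a long block.} Remove neighborhoods of the two sections. The fiber becomes a surface $S$ of genus $h$ with two boundary components. Let $a$ and $b$ be curves parallel to them. The monodromy of $X$ lifts to a relation
$$W=[\alpha,\beta]\,t_a^{p_1}t_b^{p_2}$$
in the mapping class group of $S$ (see \cite{bkm}). Here $\alpha$ and $\beta$ are the monodromies along two generators of $\pi_1(T^2)$, and $W$ is a positive word of length $e(X)$.

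Let $X_m$ be the pullback of $X$ under the $m$-fold cover of $T^2$ which unwraps the first generator. Its relation is
\begin{equation}\label{Wm}
W_m:=(\alpha^{m-1}W\alpha^{1-m})\cdots(\alpha W\alpha^{-1})\,W=[\alpha^m,\beta]\,t_a^{mp_1}t_b^{mp_2}.
\end{equation}
Since $X_m\to X$ is an unbranched cover, $\sigma(X_m)=m\sigma(X)$.

Build $\S=\S_g^1$ from $S$ by attaching a band between the two boundary components, followed by further bands. Then $a$, $b$ and the curves of $W_m$ are nonseparating in $\S$, and (\ref{Wm}) holds in $\CM$. We compare $Z(W_m)$ with $X_m$ as follows.
\begin{itemize}
\item $Z(W_m)$ is obtained from $Z_S(W_m)$ by attaching $1$-handles, which do not affect the intersection form.
\item Capping the two boundary components of the fiber attaches two $2$-handles to $Z_S(W_m)$. Each changes the signature by at most one.
\item The result is the part of $X_m$ over a disk containing the critical values. The rest of $X_m$ is a genus $h$ bundle over a one-holed torus, which has $b_2\leq4h+1$.
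\end{itemize}
By Novikov additivity, $|\sigma(W_m)-m\sigma(X)|\leq4h+3$. Therefore
\begin{equation}\label{gammaW}
\gamma(W_m)=m\,(e(X),\sigma(X))+O(1).
\end{equation}

{\em Step 2: closing up the block.} By Lemma~\ref{dominate}(2) there are positive words $B_m$ with $[\alpha^m,\beta]B_m=t_\delta^{k_1}$, where $k_1$ and $\ell(B_m)$ do not depend on $m$. Put
$$w_m=W_m\cdot P(b,mp_2)\cdot P(a,mp_1)\cdot B_m.$$
By (\ref{Wm}), Theorem~\ref{supply} and the centrality of $t_\delta$, this is a positive factorization of $t_\delta^{2k_0+k_1}$. It consists of four blocks, so Proposition~\ref{blocks}, Theorem~\ref{supply} and (\ref{gammaW}) give
$$\gamma(w_m)=m\,u_X+O(1).$$
In the same way, $w'_m=t_1^mP(c_1,m)$ is a positive factorization of $t_\delta^{k_0}$ with $\gamma(w'_m)=m\,u+O(1)$.

Let $k_2=3k_0+k_1$. The words $w_mw'_{m'}$ with $m,m'\geq1$ are positive factorizations of $t_\delta^{k_2}$, and $\gamma(w_mw'_{m'})=\gamma(w_m)+\gamma(w'_{m'})$. Hence there is a constant $K$ such that every point of $\CC$ lies within distance $K$ of $G(t_\delta^{k_2})$.

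{\em Step 3: removing the error.} By Lemma~\ref{values} there is an integer $R$ such that every vector $\rho\in\Lambda$ with $|\rho|\leq K$ can be written as $i(-1,1)+j(10,-6)$ with $|i|,|j|\leq R$. By Lemma~\ref{dominate}(1), some power $t_\delta^{k_3}$ has a positive factorization of the form
$$(t_{a_1}t_{a_2}t_{a_3}t_{a_4})^{2R}\,(t_{d_1}t_{d_2})^{2R}\,B.$$
Perform the substitution of Lemma~\ref{values}(2) in $R+i$ of the first $2R$ factors, and that of Lemma~\ref{values}(3) in $R+j$ of the next $2R$. Let $z$ be the value of $\gamma$ for $i=j=0$; it lies in $\Lambda$ by (\ref{lattice}). We see that $G(t_\delta^{k_3})$ contains $z+\rho$ for every $\rho\in\Lambda$ with $|\rho|\leq K$.

Now let $\eta\in\Lambda\cap\CC$. Choose $\eta'\in G(t_\delta^{k_2})$ with $|\eta-\eta'|\leq K$. By (\ref{lattice}), $\eta-\eta'\in\Lambda$. So by (b),
$$z+\eta=\eta'+\big(z+(\eta-\eta')\big)\in G(t_\delta^{k_2+k_3}).\qedhere$$
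\end{proof}

We need fibrations in which $\sigma(X)/e(X)$ is close to $\frac13$ and $p$ is small compared with $e(X)$. The arrangement of curves in the following proof is Hirzebruch's \cite{h}. We use a cyclic cover in place of his abelian one, and we add a fibration.

\begin{Prop}\label{hirzebruch}
For each $n\geq2$ there is a Lefschetz fibration $X^{(n)}\to T^2$ with only nonseparating vanishing cycles and with two disjoint sections of square $-n$, for which
$$h=1+\tfrac92\,n^2(n-1),\qquad e(X^{(n)})=n^5,\qquad\sigma(X^{(n)})=\tfrac13(n^5-4n^3).$$
\end{Prop}

\begin{proof}
Let $\zeta=e^{i\pi/3}$ and $E=\IC/\IZ[\zeta]$. In $E\times E$ consider the subgroups
$$L_1=\{y=0\},\quad L_2=\{x=0\},\quad L_3=\{y=x\},\quad L_4=\{y=\zeta x\}.$$
Since $\zeta$ and $1-\zeta$ are units, addition $L_i\times L_j\to E\times E$ is an isomorphism for $i\neq j$. Let $T$ be the set of the $n^4$ points of order dividing $n$. Each $L_j$ has $n^2$ translates which meet $T$, and each of them contains $n^2$ points of $T$. Exactly one translate of each $L_j$ passes through a given point of $T$, and these $4n^2$ curves have no other intersections.

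Let $M$ be the blow-up of $E\times E$ at $T$, and let $\mathcal E$ be the exceptional divisor. Let $D_j$ be the union of the proper transforms of the chosen translates of $L_j$, and put $D=D_1+\dots+D_4$. Then $D$ is a disjoint union of $4n^2$ elliptic curves of square $-n^2$, and
$$K_M=\mathcal E,\qquad\mathcal E^2=-n^4,\qquad\mathcal E\cdot D=4n^4,\qquad D^2=-4n^4.$$
We have $[D_j]=n^2[L_j]-[\mathcal E]$, so the class $[D_1]+[D_2]-[D_3]-[D_4]$ is divisible by $n$. Hence there is a homomorphism $H_1(M\setminus D)\to\IZ/n$ which sends the meridians of $D_1,D_2,D_3,D_4$ to $1,1,-1,-1$. Let $X=X^{(n)}\to M$ be the associated cyclic branched cover. It is a smooth complex surface, totally ramified over $D$. Since $e(D)=0$, we get $e(X)=n\,e(M)=n^5$. Also
$$K_X^2=n\Big(\mathcal E+\frac{n-1}{n}D\Big)^2=3n^5-4n^3.$$
The value of $\sigma(X)$ follows from $K_X^2=3\sigma(X)+2e(X)$.

The map $(x,y)\mapsto x+y$ induces $M\to E$ and $f:X\to E$. Its restrictions to $L_1,\dots,L_4$ are unbranched covers of degrees $1,1,4,3$. So $D$ is transverse to all fibers of $M\to E$ and meets each of them in $9n^2$ points. A smooth fiber of $M\to E$ is a torus. Its preimage in $X$ is connected, of genus $h$ with $2h-2=9n^2(n-1)$.

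A singular fiber of $M\to E$ consists of a torus and $n^2$ exceptional spheres, each meeting the torus in one node. The nodes do not lie on $D$. So the critical points of $f$ are the preimages of these nodes, and they are nondegenerate. Each sphere meets $D$ in $4$ points, and the torus meets $D$ in $5n^2$ points, so each component has connected preimage. The preimage of a sphere meets the preimage of the torus in $n\geq2$ nodes. Hence every vanishing cycle is nonseparating. A small perturbation near the critical points puts them in distinct fibers.

Finally, any two components of $D_1$ are disjoint sections of $M\to E$. The curves over them are disjoint sections of $f$, of square $-n^2/n=-n$.
\end{proof}

\section{Applications}

The first corollary is our main result on the geography of Stein fillings. We write $Y(\phi)$ for the contact $3$-manifold supported by the open book $(\S_g^1,\phi)$.

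\begin{Cor}\label{main}
For every $\eps>0$ there is an integer $g_\eps$ with the following property. Let $g\geq g_\eps$, and let $\phi$ be a mapping class of $\S_g^1$ which has a positive factorization, for instance the identity. Then there are integers $r$ and $e_0$ such that every pair of integers $(e,\sigma)$ with
$$e\geq e_0,\qquad e+\sigma\equiv r\pmod4,\qquad-\Big(\frac35-\eps\Big)e\leq\sigma\leq\Big(\frac13-\eps\Big)e$$
is realized by a simply connected Stein filling of $Y(t_\delta\phi)$.
\end{Cor}

\begin{proof}
For $X=X^{(n)}$ we have $p=2n$, so
\begin{equation}\label{uX}
u_X=\Big(n^5+18n,\ \tfrac13(n^5-4n^3)-10n\Big).
\end{equation}
Fix $n$ so large that this vector has slope greater than $\max(0,\frac13-\eps)$. Apply Theorem~\ref{transfer} to a surface $\S'$ of genus $g'=h+1$, with boundary curve $\delta'$. We obtain $k$ and $z$ with $z+(\Lambda\cap\CC)\subset G(t_{\delta'}^k)$.

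Choose $g_\eps$ with $4g_\eps+2>k(4g'+2)$, and let $g\geq g_\eps$. Embed $\S'$ in $\S=\S_g^1$ as a neighborhood of $c_1\cup\dots\cup c_{2g'}$. Put $x=t_1\cdots t_{2g'}$, $y=t_{2g'+1}\cdots t_{2g}$ and $s=4g+2$. By (\ref{long}), applied to both surfaces,
$$t_\delta=(xy)^s=t_{\delta'}^k\,Q,\qquad Q=x^{s-k(4g'+2)}\,(x^{1-s}yx^{s-1})\cdots(x^{-1}yx)\,y.$$
The positive word $Q$ contains all of $t_1,\dots,t_{2g}$.

Fix a positive factorization $w_\phi$ of $\phi$. If $w$ is any positive factorization of $t_{\delta'}^k$ on $\S'$, then $wQw_\phi$ is one of $t_\delta\phi$ on $\S$. By Theorem~\ref{stein}, $Z(wQw_\phi)$ is a Stein filling of $Y(t_\delta\phi)$. It is simply connected, because the curves $c_i$ normally generate $\pi_1(\S)$.

Passing from $\S'$ to $\S$ adds only $1$-handles, so it does not change $\gamma(w)$. Since $t_{\delta'}$ acts trivially on $H_1(\S)$, Proposition~\ref{blocks} gives
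$$\gamma(wQw_\phi)=\gamma(w)+\gamma(Qw_\phi).$$
Hence the pairs $(e,\sigma)$ of these fillings include a set $z'+(\Lambda\cap\CC)$ with $z'\in\IZ^2$. Let $r$ be the sum of the coordinates of $z'$. The edges of $\CC$ have slopes $-\frac35$ and more than $\frac13-\eps$. So $z'+\CC$ contains all points of the sector in the statement with $e$ sufficiently large.
\end{proof}

\begin{Cor}\label{every}
There is an integer $g_0$ such that, for each of the following contact $3$-manifolds, every integer is the signature of infinitely many simply connected Stein fillings with distinct Euler characteristics.
\begin{itemize}
\item[(1)] $Y(t_\delta\phi)$, where $g\geq g_0$ and $\phi$ has a positive factorization. For $\phi=1$ this is the circle bundle of Euler number $-1$ over a closed surface of genus $g$.
\item[(2)] $Y(t_\delta^k\phi)$, where $g\geq g_0$, $\phi$ is arbitrary, and $k$ is large in terms of $\phi$.
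\item[(3)] The link of the singularity $x^a+y^b+z^c=0$ with its canonical contact structure, where $a$ and $b$ are coprime, $(a-1)(b-1)\geq2g_0$ and $c\geq ab$. This is an integral homology sphere when $c$ is coprime to $ab$.
\end{itemize}
In particular, the signature of the Stein fillings of a fixed contact $3$-manifold need not be bounded above.
\end{Cor}

\begin{proof}
Take $g_0=g_\eps$ with $\eps=\frac14$. For any given $\sigma$, the inequalities in Corollary~\ref{main} then hold for all large $e$. This proves (1). Part (2) follows from (1) and Lemma~\ref{dominate}(1).

In (3), the argument of $z$ defines an open book which supports the canonical contact structure \cite{cnp}. Its page is the Milnor fiber of $x^a+y^b$, which has genus $\frac12(a-1)(b-1)$ and connected boundary. Its monodromy is $\psi^c$, where $\psi$ is the monodromy of the $(a,b)$ torus knot. The class $\psi$ has a positive factorization and $\psi^{ab}=t_\delta$. So $\psi^c=t_\delta\psi^{c-ab}$, and (1) applies.
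\end{proof}

Closing up the fillings gives a statement about pencils of a fixed genus. As usual, $c_1^2=3\sigma+2e$ and $\chi=\frac14(\sigma+e)$.

\begin{Cor}\label{pencils}
Let $\eps>0$, and let $g$ be sufficiently large in terms of $\eps$. Then every pair of integers $(\chi,c_1^2)$ with $\chi$ sufficiently large and
$$(2+\eps)\chi\leq c_1^2\leq(9-\eps)\chi$$
is realized by a simply connected symplectic $4$-manifold which has a genus $g$ Lefschetz pencil with one base point.
\end{Cor}

\begin{proof}
Take $\phi=1$ in the proof of Corollary~\ref{main}. Each $\bar Z(wQ)$ is simply connected and has a section of square $-1$. Blowing it down gives a pencil with one base point on a symplectic $4$-manifold \cite{gs}. By (\ref{closed}), its pair $(e,\sigma)$ differs from $\gamma(w)$ by a fixed vector of $\Lambda$. The linear map $(e,\sigma)\mapsto(\chi,c_1^2)$ takes $\Lambda$ bijectively onto $\IZ^2$, and it takes the slopes $-\frac35$ and $\frac13$ to $2$ and $9$.
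\end{proof}

\begin{Rems}
1. The congruence in Corollary~\ref{main} is necessary. Every closed contact $3$-manifold has a concave symplectic filling \cite{eh}. Fix one and glue it to each Stein filling. This produces closed symplectic $4$-manifolds and shifts $(e,\sigma)$ by a constant vector. So $e+\sigma$ is constant modulo $4$ on the Stein fillings.

2. Suppose that some contact $3$-manifold had Stein fillings with $e\to\infty$ and $\limsup\sigma/e>\frac13$. The same gluing would give closed symplectic $4$-manifolds with $b_2^+>1$ and $c_1^2>9\chi$. Thus the constant $\frac13$ is best possible if the symplectic BMY inequality holds.

3. A complex projective surface with a holomorphic pencil as in Corollary~\ref{pencils} satisfies $c_1^2\leq(2g-3)^2$, by the Hodge index theorem. So all but finitely many of the pairs in that corollary are out of reach of holomorphic pencils of this genus.
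\end{Rems}

\section{Examples}

The table lists the invariants of $X=X^{(n)}$ and the vector (\ref{uX}) for a few values of $n$. The last column is the limit of $\sigma/e$ along the fillings $Z(w_m)$ from the proof of Theorem~\ref{transfer}.
$$
\begin{array}{r|r|r|r|c|r}
n&h&e(X)&\sigma(X)&u_X&\lim\sigma/e\\ \hline
2&19&32&0&(68,-20)&-0.294\ldots\\
3&82&243&45&(297,15)&0.050\ldots\\
4&217&1024&256&(1096,216)&0.197\ldots\\
5&451&3125&875&(3215,825)&0.256\ldots\\
10&4051&100000&32000&(100180,31900)&0.318\ldots
\end{array}
$$

The first useful case is $n=3$. Each sheet of the cover $X_m\to X$ contributes $243$ vanishing cycles and $45$ to the signature. It also lowers the square of each of the two sections by $3$. Compensating for these $6$ twists takes $54$ further vanishing cycles and lowers the signature by $30$. The net gain in signature is $15$ per sheet.

Consequently, for every $g\geq83$ there is a $k$ such that $Y(t_\delta^k)$, the circle bund'le of Euler number $-k$ over a closed surface of genus $g$, has Stein fillings of every signature.

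\section{Final Remark}

The contact manifold in Corollary~\ref{main} depends on $\eps$. We have not shown that a single contact manifold has Stein fillings with $\sigma/e\to\frac13$.

We have also made no attempt to minimize the genus of the page, but some lower bound on it is needed. On $\S_2^1$, all positive factorizations of a given mapping class can be completed by one fixed word to factorizations of a power of $t_\delta$. Matsumoto's formula \cite{ma} then gives $\sigma(w)=-\frac35\ell(w)+\text{const}$, so their signatures are bounded above.

\end{document}
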